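# Directed Steiner Tree with Any Constant Connectivity

Claude

*Autonomous unpublished manuscript*

## Abstract

The $k$-connected directed Steiner tree problem ($k$-DST) asks for a cheapest subgraph with $k$ edge-disjoint paths from a root to each terminal. In general digraphs, nontrivial approximations were known only for $k\le 2$. For every constant $k$, we reduce $k$-DST to ordinary directed Steiner tree in deterministic polynomial time, losing a factor $O(\log^2 n)$. This gives a polylogarithmic approximation in quasi-polynomial time and an $O(n^\varepsilon)$-approximation in polynomial time. We also obtain polynomial-time polylogarithmic approximations for planar $k$-DST and for undirected $k$-vertex-connected group Steiner tree.

## 1. Introduction

An instance of $k$-DST consists of a directed multigraph $G=(V,E)$ with costs $c\ge0$, a root $r$, and $h\ge2$ terminals. We want a cheapest subgraph with $k$ edge-disjoint $r$–$t$ paths for each terminal $t$. We assume the instance is feasible, write OPT for its optimum, and put $n=|V|+|E|$. Solving each terminal separately gives the trivial ratio $h$.

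### Previous results

- **$k=1$ (DST).** The best ratios are $O(h^\varepsilon)$ in polynomial time [Z, C+] and $O(\log^2h/\log\log h)$ in quasi-polynomial time [GLL, GN]. A ratio $\log^{2-\varepsilon}n$ is impossible unless NP has quasi-polynomial Las Vegas algorithms [HK].
- **$k=2$.** Answering a question of Feldman, Kortsarz and Nutov [FKN], Grandoni and Laekhanukit [GL] obtained ratio $O(d^3\log d\cdot h^{2/d}\log n)$ in time $n^{O(d)}$. They decompose the optimum into two divergent arborescences, and point out that this decomposition fails for $k\ge3$.
- **$k\ge3$.** Algorithms were known for special cases, such as bounded depth [L] and quasi-bipartite graphs [CLWZ, N]. Liao, Chen, Laekhanukit and Zhang [LCLZ] prove hardness $\Omega(2^{k/2}/k)$, and hardness $\Omega(h/\log h)$ for unbounded $k$, unless NP = ZPP. They record that no nontrivial approximation is known in general digraphs for $k\ge3$. To my knowledge this has remained so, even for $k=3$.

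### New results

**Theorem 1.** There is a deterministic $n^{O(k)}$-time algorithm that, given an $\alpha$-approximation oracle for DST instances of size $n^{O(k)}$, approximates $k$-DST within
$$2^{O(k^2)}\,\alpha\,\log n\,\log h .$$

Thus, for every constant $k$, $k$-DST has an $O(\log^4 n/\log\log n)$-approximation in quasi-polynomial time. Any polynomial-time polylogarithmic approximation for DST would also carry over.

**Theorem 2.** For every integer $1\le d\le\log h$, $k$-DST has a randomized $2^{O(k^2)}d^2h^{2/d}\log^2n\log h$-approximation in time $n^{O(k+d)}$. For constant $k$ and $\varepsilon>0$, this gives ratio $O(h^\varepsilon\log^2n)$ in polynomial time.

Both theorems also hold for internally vertex-disjoint paths, by the usual vertex splitting.

**Theorem 3.** The following problems have randomized $2^{O(k^2)}\log^5n$-approximations in time $n^{O(k)}$, where $n$ is the size of the instance.

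- (a) $k$-DST in planar digraphs.
- (b) Undirected $k$-vertex-connected group Steiner tree. Here we are given edge costs, a root $r$, and groups of non-root vertices. For each group we must buy $k$ paths from $r$ to the group that pairwise share only $r$.

Polylogarithmic ratios were known for the edge-connectivity analogue of (b) [CLLZ] and for group connectivity in graphs of low treewidth [CDELV]. I know of none for (b) in general graphs with $k\ge3$.

### Method and credit

We follow the approach that Chekuri and Jain [CJ] use for undirected non-uniform fault models. Raise connectivity one unit at a time, and cover the $n^{O(k)}$ violating *edge sets* instead of the exponentially many vertex cuts. A *cut-cover lemma*, originating in [GuKR], shows that simple objects drawn from the optimum suffice for this. We also borrow from [CJ, CLLZ] the idea of creating a demand for every possible state of a few pieces broken by a failure.

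Those papers rely on tree embeddings, which are unavailable in digraphs. We replace them in three steps.

1. We prove a directed cut-cover lemma for failures that affect only a few designated paths (Section 2).
2. We designate paths that work for all *popular* failures (Sections 3 and 4). This uses random sampling of important cuts, an idea from [MR, CHM]. The limited overlap of important cuts was recently used for connectivity oracles in [ASW].
3. A multiplicative-weights argument shows that repairing the popular failures $O(2^k\log h)$ times repairs all failures (Section 5).

### Setting

We identify subgraphs with edge sets. "Reachable" means reachable from $r$. Paths may have no edges, and $\log$ is base 2.

One DST call gives connectivity 1. It remains to raise connectivity from $\ell$ to $\ell+1$, for $1\le\ell<k$. Let $\Gamma$ be the current subgraph. For each terminal $t$, fix edge-disjoint simple $r$–$t$ paths $P_t^1,\dots,P_t^\ell$ in $\Gamma$. These paths stay fixed as $\Gamma$ grows during this augmentation.

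A **$t$-cut** is a set $F\subseteq\Gamma$ of $\ell$ edges such that $t$ is unreachable in $\Gamma-F$. It has exactly one edge on each $P_t^i$, denoted $f_i$. We call $(t,F)$ a **violation**. There are at most $n^{\ell+1}$ violations. An edge set $E'$ **repairs** $(t,F)$ if $t$ is reachable in $(\Gamma\cup E')-F$.

A terminal $t$ is **active** if it has a $t$-cut. By Menger's theorem, the augmentation is complete when no terminal is active.

## 2. A directed cut-cover lemma

A **scheme** is a family of disjoint edge sets, called classes. Each class $Y$ is contained in a specified path $Q(Y)$ of $\Gamma$ and is ordered along that path. Let $X$ be the union of the classes.

The scheme **exposes** a violation $(t,F)$ if it has classes $Y_1,\dots,Y_\ell$ such that:

- **(E1)** $f_i\in Y_i$ and $Q(Y_i)\cap F=\{f_i\}$ for each $i$;
- **(E2)** the first vertex of each $Q(Y_i)$ is reachable in $\Gamma-F$;
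- **(E3)** every edge of every other class has its tail reachable in $\Gamma-F$.

A **demand** consists of an exposed violation $(t,F)$ and, for each $i$, a possibly empty initial segment of the edges of $Y_i$ that follow $f_i$. The edges in these segments are **dark**. All other edges of $X\setminus F$ are **lit**. Put
$$S=\{r\}\cup\{\text{heads of lit edges}\},\qquad D=\{t\}\cup\{\text{tails of dark edges}\}.$$
An edge set $E'$ **serves** the demand if $E'-X$ contains a path from $S$ to $D$. There are at most $n^{2\ell+1}$ demands.

**Lemma 4.** If $E'$ serves all demands, then it repairs all exposed violations.

*Proof.* Let $(t,F)$ be exposed, and let $R$ be the reachable set of $(\Gamma\cup E')-F$. Suppose $t\notin R$. Declare an edge of $X\setminus F$ dark when its tail is outside $R$.

By (E3), dark edges occur only in $Y_1,\dots,Y_\ell$. By (E1) and (E2), no edge of $Y_i$ before $f_i$ is dark. If an edge of $Y_i$ after $f_i$ has its tail in $R$, then by (E1) so do all later edges of $Y_i$. So we have defined a demand.

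This demand has $S\subseteq R$ and $D\cap R=\emptyset$. A path serving it therefore leaves $R$ while avoiding $X\supseteq F$, a contradiction. ∎

Let $E^*$ be an optimal $k$-DST solution. Let $U$ consist of $r$ and the heads of the edges in $X$.

**Lemma 5 (cut-cover).** There is a family of arborescences in $E^*-X$, with roots in $U$, such that:

- every edge lies in at most $2\ell+3$ of them;
- for every demand, one of them has its root in $S$ and contains a vertex of $D$.

*Proof.* Order the classes arbitrarily. For a vertex $v$, let $X(v)$ be the set of edges of $X$ whose head can reach $v$ in $E^*-X$. Take the first $\ell+1$ classes that meet $X(v)$, or all of them if there are fewer. In each such class, $v$ *keeps* the first and the last edge belonging to $X(v)$.

Suppose $v$ keeps $e$, and $u$ lies on a path from the head of $e$ to $v$ in $E^*-X$. Then $e\in X(u)\subseteq X(v)$, so $u$ also keeps $e$. Hence the vertices keeping $e$, if there are any, form the vertex set of an arborescence $B_e\subseteq E^*-X$ rooted at the head of $e$.

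Add an arborescence $B_r$ spanning the vertices reachable in $E^*-X$. Each vertex, and hence each edge, lies in at most $2(\ell+1)+1$ arborescences.

Now fix a demand. Since $|F|<k$, there is an $r$–$t$ path in $E^*-F$. Stop it just before its first dark edge, if it has one. Of what remains, take the part after the last lit edge, if there is one. The result is a path in $E^*-X$ from $S$ to some $v\in D$.

If this path starts at $r$, use $B_r$. Otherwise $X(v)$ contains a lit edge $e$, and it suffices to show that $v$ keeps some lit edge.

- If $X(v)$ meets more than $\ell$ classes, then $v$ keeps an edge outside $Y_1\cup\dots\cup Y_\ell$. That edge is lit.
- Otherwise $v$ keeps the first and last edges of $X(v)$ in the class of $e$. The lit edges of a class form the union of a prefix and a suffix, so one of these two edges is lit. ∎

**Lemma 6.** One oracle call repairs all violations exposed by a scheme, at cost at most $(2\ell+3)\,\alpha\,\mathrm{OPT}$.

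*Proof.* For each $u\in U$, take a copy $G^u$ of $G-X$. Join a new root to the vertex $u$ of $G^u$ by a zero-cost edge. For each demand, create the group
$$\{\text{the copy of }v\text{ in }G^u:\ u\in S,\ v\in D\}.$$
Call the problem of reaching a vertex of every group the **group instance** of the scheme. It becomes a DST instance when we add a terminal for each group, with zero-cost edges from the group's members.

By Lemma 5, its optimum is at most $(2\ell+3)\mathrm{OPT}$. Any solution projects to an edge set of $G$ that costs no more and serves all demands. Apply Lemma 4. ∎

## 3. Closest cuts

All edges and walks in this section belong to $\Gamma$.

An edge set $K$ **blocks** an edge $e$ if every walk that starts at $r$ and ends with $e$ contains an edge of $K$. In particular, $K$ blocks its own edges. It blocks a set if it blocks every edge of that set. Blocking is transitive.

Call $K$ **closest** if no $K'\ne K$ with $|K'|\le|K|$ blocks $K$. Let $\mathcal B(A)$ be the family of closest sets of size at most $\ell$ that block $A$ and have no proper subset blocking $A$. Write $\mathcal B(e)$ for $\mathcal B(\{e\})$.

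We use the following standard theorem ([M, CLL]; for digraphs see [CHM] and [Cy+, Chapter 8]).

> **Important cuts.** Let $r\ne z$ be vertices of a digraph. For an $r$–$z$ edge cut $K$, let $Z(K)$ be the set of vertices that can reach $z$ after $K$ is deleted. Call $K$ *important* if it is inclusion-minimal and no $r$–$z$ cut $K'$ with $|K'|\le|K|$ has $Z(K')\supsetneq Z(K)$. There are at most $4^\ell$ important cuts of size at most $\ell$.

**Lemma 7.**

- (a) Every subset of a closest set $C$ is closest, and no $f\in C$ is blocked by $C\setminus\{f\}$.
- (b) Suppose $K'$ blocks no edge of $K\setminus K'$, and $K$ blocks no edge of $K'\setminus K$. If both $K$ and $K'$ block $e$, then so does $K\cap K'$.
- (c) $|\mathcal B(A)|\le4^\ell$ for every edge set $A$.

*Proof.* (a) Let $K\subseteq C$, and let $K'$ block $K$ with $|K'|\le|K|$. Then $K'\cup(C\setminus K)$ blocks $C$ and is no larger than $C$, so it equals $C$. This forces $K'=K$. For the second assertion, note that otherwise $C\setminus\{f\}$ would block $C$.

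(b) Suppose a walk $W$ from $r$ ending with $e$ avoids $K\cap K'$. Let $f$ be its last edge in $K\cup K'$, say $f\in K\setminus K'$. Some walk from $r$ ending with $f$ avoids $K'$. Continuing it along the rest of $W$ shows that $K'$ does not block $e$, a contradiction.

(c) Redirect every edge of $A$ to end at a new vertex $z$. The sets blocking $A$ in $\Gamma$ are exactly the $r$–$z$ cuts of the new graph. We show that each $K\in\mathcal B(A)$ is important.

If it is not, take a cut $K'$ with $|K'|\le|K|$ and $Z(K')\supsetneq Z(K)$. As $K$ is closest, some walk in $\Gamma-K'$ from $r$ ends with an edge $f\in K$. This walk avoids $A$, since $K'$ blocks $A$. It is therefore also a walk in the new graph. By minimality of $K$, the head of $f$ lies in $Z(K)\subseteq Z(K')$. So $K'$ is not a cut, a contradiction. ∎

**Lemma 8.** Each active terminal $t$ has a $t$-cut $C_t=\{a_t^1,\dots,a_t^\ell\}$, with $a_t^i\in P_t^i$, such that:

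- (a) for every $t$-cut $F$, the set $C_t$ blocks $F$, and $a_t^i$ is at or before $f_i$ on $P_t^i$;
- (b) $C_t$ is closest;
- (c) $C_t$ blocks every edge of $P_t^i$ from $a_t^i$ onward.

*Proof.* Consider the vertex sets that contain $r$, omit $t$, and have exactly $\ell$ leaving edges. By submodularity they are closed under intersection. Let $R_t$ be the smallest one, and let $C_t$ be its set of leaving edges. Then $C_t$ blocks every edge whose head is outside $R_t$. The path $P_t^i$ leaves $R_t$ exactly once and ends outside it, which gives (c).

The edges leaving the reachable set of $\Gamma-F$ are exactly $F$. That set therefore contains $R_t$, so $C_t$ blocks $F$. Whenever a $t$-cut $F'$ blocks $F$, the prefix of $P_t^i$ ending with $f_i$ must contain $f'_i$. This gives (a).

A set of at most $\ell$ edges that blocks $C_t$ is itself a $t$-cut. It and $C_t$ then block each other, so they agree on every $P_t^i$. This gives (b). ∎

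The $i$-th **remaining path** of an active terminal $t$ is the part of $P_t^i$ from $a_t^i$ onward.

Suppose $C_t$ blocks a set $A$. By Lemma 7(a,b), the subsets of $C_t$ that block $A$ are closed under intersection. Let $K_t(A)$ be the smallest one. Then
$$K_t(A)\in\mathcal B(A). \tag{1}$$

**Lemma 9.** Suppose $K\subseteq C_t$ blocks an edge $e$ on the $i$-th remaining path of $t$. Then $a_t^i\in K$, and $K$ blocks every edge of that path up to $e$.

*Proof.* The prefix of $P_t^i$ ending with $e$ meets $C_t$ only in $a_t^i$, so $a_t^i\in K$. Suppose a walk from $r$ avoiding $K$ ended with an edge between $a_t^i$ and $e$. We could continue it along $P_t^i$ to $e$, still avoiding $K$, a contradiction. ∎

## 4. Exposing the popular violations

For an active terminal $t$, a **$t$-tuple** is a set $A$ obtained by choosing a nonempty $I\subseteq[\ell]$ and, for each $i\in I$, one edge of the $i$-th remaining path of $t$. We call $I$ its *index set*. By Lemma 8, every nonempty subset of a $t$-cut is a $t$-tuple, and $C_t$ blocks every $t$-tuple.

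We maintain a weight $w(t,I)>0$ for each active $t$ and each nonempty $I\subseteq[\ell]$. Write $w_t(A)=w(t,I)$ when $A$ is a $t$-tuple with index set $I$. The weights will satisfy
$$\sum_{t:\ A\text{ is a }t\text{-tuple}}w_t(A)\le1\qquad\text{for every edge set }A. \tag{2}$$

Define
$$L(K,A)=\sum_{s:\ A\text{ is an }s\text{-tuple},\ K_s(A)=K}w_s(A),$$
and set
$$\theta=\frac1{6\cdot64^\ell},\qquad q=\frac1{2\ell^24^\ell},\qquad p=\frac{(q^2\theta)^\ell}{4}=2^{-O(\ell^2)}.$$
A violation $(t,F)$ is **popular** if $L(K_t(A),A)\ge\theta$ for every nonempty $A\subseteq F$.

**Lemma 10.** Given weights satisfying (2), we can find $O(p^{-1}\ell\log n)$ schemes that together expose every popular violation, in deterministic time $n^{O(\ell)}$. Each scheme has at most $\ell2^\ell h$ classes.

*Proof.* We construct a random scheme that exposes each popular violation with probability at least $p$, and then derandomize.

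**Step 1: marking.** Mark each edge of $\Gamma$ independently with probability $q$. Let $M$ be the set of marked edges $f$ such that no member of $\mathcal B(f)$ other than $\{f\}$ is entirely marked. We claim:
$$\text{for each edge }e,\text{ at most one member of }\mathcal B(e)\text{ is contained in }M. \tag{3}$$

Let $K,K'$ be two such members. Suppose $K'$ blocks some $f\in K\setminus K'$. By Lemma 7(a), a minimal subset of $K'$ blocking $f$ belongs to $\mathcal B(f)$. It is entirely marked and differs from $\{f\}$, contradicting $f\in M$. The same argument applies with $K$ and $K'$ exchanged. By Lemma 7(b), $K\cap K'$ blocks $e$. Minimality now gives $K=K'$, proving (3).

**Step 2: paths.** A *slot* is a pair $(K,i)$, where $i\in[\ell]$ and $K$ is a nonempty subset of $C_s$ for at least one active $s$. There are at most $\ell2^\ell h$ slots.

Independently of everything else, each slot $(K,i)$ draws at most one triple $(s,A_0,a)$ with $s$ active and
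$$a\in A_0\subseteq K\subseteq C_s.$$
This triple has probability $q\,w_s(A_0)$. There are at most $\ell2^\ell$ choices of $(A_0,a)$, so by (2) the total probability is at most
$$q\ell2^\ell=\frac1{2\ell2^\ell}. \tag{4}$$
With the remaining probability the slot is *empty*.

If $(s,A_0,a)$ is drawn, take the remaining path of $s$ that starts with $a$. Let $Q_{K,i}$ consist of its edges that are blocked by $K$. By Lemma 9, $Q_{K,i}$ is a path starting with $a$.

**Step 3: classes.** For each nonempty slot $(K,i)$ with $K\subseteq M$, form the class
$$Y_{K,i}=\{e\in Q_{K,i}:\ K\in\mathcal B(e)\},$$
with specified path $Q_{K,i}$. By (3), classes with different $K$ are disjoint. If an edge lies in several classes with the same $K$, retain it only in the one with the smallest $i$. This defines a scheme.

**The good event.** Fix a popular violation $(t,F)$, and put $K_i=K_t(\{f_i\})$. This set is nonempty by Lemma 9.

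Let $f\in C_t$ and $K\in\mathcal B(f)$ with $K\ne\{f\}$. Minimality gives $f\notin K$, so Lemma 7(a) gives $K\not\subseteq C_t$. Choose one edge of $K\setminus C_t$ for each such pair $(f,K)$, and let $J$ be the set of chosen edges. By Lemma 7(c), $|J|\le\ell4^\ell$.

Consider three independent events.

- **(G1)** All edges of $C_t$ are marked, and no edge of $J$ is marked.
- **(G2)** For each $i$, the slot $(K_i,i)$ is nonempty and $Q_{K_i,i}\cap F=\{f_i\}$.
- **(G3)** Every other slot $(K,j)$ with $K\subseteq C_t$ is empty.

Event (G1) has probability at least $q^\ell(1-q|J|)\ge q^\ell/2$. Event (G3) concerns at most $\ell2^\ell$ slots, so by (4) it has probability at least $1/2$.

For (G2), fix $i$, and let $A$ be the set of edges of $F$ blocked by $K_i$. Since $f_i\in A$, we have $K_t(A)=K_i$. Popularity gives $L(K_i,A)\ge\theta$.

Take any terminal $s$ counted in $L(K_i,A)$. Let $A_0$ consist of the first edges of those remaining paths of $s$ that meet $A$. Let $a$ be the first edge of the one containing $f_i$. By Lemma 9,
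$$a\in A_0\subseteq K_s(A)=K_i\subseteq C_s.$$
So the slot $(K_i,i)$ draws $(s,A_0,a)$ with probability $q\,w_s(A_0)=q\,w_s(A)$.

The resulting path contains $f_i$. All its edges are blocked by $K_i$, so any edge of $F$ on it belongs to $A$. Since $A$ is an $s$-tuple, $f_i$ is the only such edge. Summing over $s$, the slot satisfies its condition with probability at least $q\theta$.

The $\ell$ slots in (G2) are distinct, so (G2) has probability at least $(q\theta)^\ell$. All three events therefore hold with probability at least $p$.

**The good event implies exposure.** By (G1), $C_t\subseteq M$. Put $Y_i=Y_{K_i,i}$.

By (1), $K_i\in\mathcal B(f_i)$. By (G2) and (G3), $f_i$ lies on $Q_{K_i,i}$ and on no $Q_{K_i,j}$ with $j\ne i$. Hence $f_i\in Y_i$, and (E1) holds.

The path $Q_{K_i,i}$ starts with some edge $a_t^j\in C_t$. By Lemma 8(a), the part of $P_t^j$ before that edge avoids $F$. This gives (E2).

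Finally, suppose an edge $e\in Y_{K,j}$ has its tail unreachable in $\Gamma-F$. Then $F$ blocks $e$, and hence so does $C_t$. Both $K$ and $K_t(\{e\})$ belong to $\mathcal B(e)$ and lie in $M$. By (3) they are equal, so $K\subseteq C_t$. By (G3), $Y_{K,j}$ is one of $Y_1,\dots,Y_\ell$. This gives (E3).

**Derandomization.** The families $\mathcal B(e)$, the cuts $C_t$, and the popular violations can all be computed by enumerating sets of at most $\ell$ edges.

Each good event is a conjunction of conditions on individual independent variables, namely marks and slots. Its probability, conditioned on any partial assignment, is therefore an explicit product. The method of conditional expectations finds a scheme exposing at least a $p$-fraction of any given set of popular violations.

Apply this repeatedly to the popular violations not yet exposed. The number of rounds is $O(p^{-1}\ell\log n)$. It is also at most $n^{\ell+1}$, which gives the running time. ∎

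## 5. Few stages suffice

Start with $w(t,I)=1/h$, which satisfies (2). Put $\eta=2^{-\ell-1}$. While some terminal is active, perform the following **stage**.

1. Use Lemmas 10 and 6 to repair all popular violations. Let $\Gamma'\supseteq\Gamma$ be the resulting graph. Primed symbols refer to $\Gamma'$.
2. For each $t$ still active, $C'_t$ is also a $t$-cut of $\Gamma$. The violation $(t,C'_t)$ was not repaired, so it was not popular. Choose a nonempty $A_t\subseteq C'_t$ with
$$L(K_t(A_t),A_t)<\theta, \tag{5}$$
where $L$ and $K_t$ refer to $\Gamma$ and the old weights. Let $I_t$ be the index set of $A_t$.
3. Multiply each $w(t,I_t)$ by 4. Then divide all weights by $1+\eta$, and replace $\Gamma$ by $\Gamma'$.

**Lemma 11.** Each stage preserves (2), and there are at most $2^\ell\log h+1$ stages.

*Proof.* Fix an edge set $B$. By Lemma 8(a), remaining paths only shrink. So if $B$ is a $t$-tuple in $\Gamma'$, it was one in $\Gamma$, with the same index set. The old weights of these terminals contribute at most 1 to the sum (2) for $B$.

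Let $T_B$ be the set of terminals $t$ for which $B$ is a $t$-tuple in $\Gamma'$ with index set $I_t$. The multiplication in step 3 increases the sum by $3\sum_{t\in T_B}w_t(A_t)$, measured in the old weights.

For $t\in T_B$, Lemma 9 applied in $\Gamma'$ gives $A_t\subseteq K'_t(B)$. By (1) and Lemma 7(c), as $t$ ranges over $T_B$ there are:

- at most $4^\ell$ possible sets $K'_t(B)$;
- for each of these, at most $2^\ell$ possible subsets $A_t$;
- for each of those, at most $4^\ell$ possible sets $K_t(A_t)$.

So the pair $(K_t(A_t),A_t)$ takes at most $32^\ell$ values. By (5), the terminals sharing one value have total weight less than $\theta$. The increase is therefore at most $3\cdot32^\ell\theta=\eta$, and the division restores (2).

For the second claim, consider $\prod_I w(t,I)$. It starts at no less than $h^{-2^\ell}$. Every stage after which $t$ is still active multiplies it by at least
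$$4(1+\eta)^{-2^\ell}\ge4e^{-1/2}>2.$$
Applying (2) to the nonempty subsets of $C_t$ shows that each factor is at most 1. So $t$ can remain active after at most $2^\ell\log h$ stages. ∎

**Proof of Theorem 1.** For each $\ell$ there are $O(2^\ell\log h)$ stages. Each stage uses $O(p^{-1}\ell\log n)$ schemes, and each scheme costs at most $(2\ell+3)\alpha\,\mathrm{OPT}$. Summing over $\ell<k$ and adding the initial DST call gives total cost
$$2^{O(k^2)}\,\alpha\log n\log h\cdot\mathrm{OPT}.$$
All weights have the form $4^a(1+\eta)^{-b}/h$, with $a$ and $b$ bounded by the number of stages. The whole computation therefore takes time $n^{O(k)}$. ∎

## 6. Proof of Theorem 2

The group instances can have many more than $h$ groups. We show that each arborescence of Lemma 5 nevertheless needs to reach only a few vertices.

For a demand belonging to $(t,F)$, let $D^+$ be $D$ together with all vertices that can reach $t$ in $\Gamma-F$. Lemma 4 remains true with $D^+$ in place of $D$, because in its proof $t\notin R$ implies $D^+\cap R=\emptyset$.

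**Lemma 12.** Suppose a scheme has $m$ classes. Every vertex set $W$ has a subset $W_0$ of size at most $h(1+2\ell m)$ such that, for every demand, $W\cap D\ne\emptyset$ implies $W_0\cap D^+\ne\emptyset$.

*Proof.* Put all terminals of $W$ in $W_0$. Next consider each triple $(t,i,Y)$ for which some exposed violation $(t,F)$ has $f_i\in Y$. Let $f^+$ be the last edge of $Y$ arising in this way. Among the edges of $Y$ with tail in $W$, let $e_1$ be the last one at or before $f^+$, and let $e_2$ be the first one after $f^+$. Add the tails of $e_1$ and $e_2$ to $W_0$, when these edges exist. The size bound follows.

Take a demand for $(t,F)$ with $W\cap D\ne\emptyset$. If $t\in W$, we are done. Otherwise $W$ contains the tail of a dark edge $e\in Y_i$ for some $i$. Use the triple $(t,i,Y_i)$, and write $<$ for the order on $Y_i$.

If $e>f^+$, then $f_i\le f^+<e_2\le e$. So $e_2$ is dark, and its tail lies in $D$.

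Otherwise $f_i<e\le e_1\le f^+$. Let $(t,F^+)$ be an exposed violation whose $i$-th edge is $f^+$. By (E1) and (E2) for $F^+$, the head of $f_i$ is reachable in $\Gamma-F^+$. Hence $f_i$ precedes $f^+$ on $P_t^i$, since otherwise $t$ would be reachable too.

Starting at the tail of $e_1$, follow $Q(Y_i)$ through $f^+$, and then follow $P_t^i$ to $t$. This walk avoids $F$, so the tail of $e_1$ lies in $D^+$. ∎

We use two known results.

- **Height reduction** ([Z, HRZ]; see also [GL]). Given an arborescence and $N$ of its vertices, its metric closure contains an arborescence of depth at most $d$ with the same root that spans those vertices. The cost grows by a factor $O(dN^{1/d})$.
- **Group Steiner tree on trees** [GaKR]. On a rooted tree of height $d$ with $\gamma$ groups, there is a randomized polynomial-time $O(d\log\gamma)$-approximation.

For a scheme from Lemma 10, build the prefix tree of all vertex sequences $(u,v_1,\dots,v_j)$ with $u\in U$ and $0\le j\le d$. Its root is the empty sequence, and the edges leaving the root cost zero. Extending a nonempty sequence by $v$ costs the distance in $G-X$ from its last vertex to $v$. Extensions of infinite cost are omitted. The group of a demand consists of the sequences that start in $S$ and end in $D^+$.

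Apply Lemma 12 to the vertex set of each arborescence of Lemma 5. Since $m\le\ell2^\ell h$, it selects at most $2^{O(\ell)}h^2$ vertices. By height reduction, the tree instance has optimum at most $2^{O(\ell)}d\,h^{2/d}\,\mathrm{OPT}$.

We approximate this instance within $O(d\ell\log n)$ in time $n^{O(\ell+d)}$, and replace tree edges by shortest paths in $G-X$. By Lemma 4 with $D^+$, the result repairs all exposed violations.

Use this procedure in place of Lemma 6. The initial DST instance is handled by the same two results. The count of stages and schemes in Section 5 now gives Theorem 2. ∎

## 7. Proof of Theorem 3

**(a)** The group instance in Lemma 6 consists of disjoint copies of a subgraph of $G$, each attached to the new root by one edge. It is planar whenever $G$ is.

Planar directed group Steiner tree with $N$ vertices and $\gamma$ groups has a polynomial-time $O(\log^2N\log\gamma)$-approximation [CJKZZ]. Here $N=O(n^2)$ and $\gamma=n^{O(k)}$. So we can take $\alpha=O(k\log^3n)$ in the proof of Theorem 1.

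**(b)** Let $G_0$ be the undirected graph. Build a digraph $G$ as follows.

- Replace each $v\ne r$ by a zero-cost *split edge* $v^-v^+$, and put $r^+=r$.
- For each orientation $(u,v)$ of an edge with $v\ne r$, add $k$ parallel edges $u^+v^-$ of cost $c(uv)$.
- For each group $g$, add a terminal $t_g$ with $k$ parallel zero-cost edges from $v^+$, for every $v\in g$.

The *lift* of an edge set of $G_0$ consists of all copies of its edges, all split edges, and all terminal edges. An edge set is feasible exactly when its lift is feasible for $k$-DST. Paths sharing only $r$ need just one copy of each oriented edge, so $\mathrm{OPT}(G)\le2\,\mathrm{OPT}(G_0)$.

Run our algorithm on $G$, starting from the lift of an approximate group Steiner tree. We keep $\Gamma$ a lift and count costs in $G_0$. Every $t$-cut is a minimum cut of size less than $k$, so it contains only split edges. We may therefore delete all other edges from the classes of a scheme without affecting (E1)–(E3).

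Call a vertex of $G_0$ *dead* if its split edge is in $X$. Each $u\in U$ is $x^+$, where $x=r$ or $x$ is dead. Replace the copy $G^u$ in Lemma 6 by the following undirected graph $G_x$, attached to the new root at $x$.

Start with the subgraph of $G_0$ induced by $x$ and the vertices that are neither dead nor $r$. A vertex $v$ of this subgraph represents each $t_g$ with $v\in g$. For each edge $yz$ of $G_0$ with $y$ in this subgraph and $z$ dead, attach a new leaf to $y$ at cost $c(yz)$. This leaf represents $z^-$.

An arborescence of $G-X$ rooted at $x^+$ maps to a connected subgraph of $G_x$ of no greater cost. That subgraph contains $x$ and represents every terminal and every tail of an edge of $X$ that the arborescence reaches. Conversely, a path in $G_x$ from $x$ to a representative lifts to a path in $G-X$ from $x^+$ to the represented vertex.

So Lemma 6 holds with an undirected group Steiner instance. Such instances have a randomized polynomial-time $O(\log^2N\log\gamma)$-approximation [GaKR, FRT]. Again $\alpha=O(k\log^3n)$, and the bound follows. ∎

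## 8. What remains open

Our dependence on $k$ is $2^{O(k^2)}$, while the known hardness is $\Omega(2^{k/2}/k)$. We do not close this gap, and we do not obtain running time $f(k)\,n^{O(1)}$. A polynomial-time polylogarithmic approximation in general digraphs remains open already for $k=1$. By Theorem 1, solving that case would solve every constant $k$.
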